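\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amssymb}
\usepackage{amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{{\mathfrak{h}}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\tD}{\widetilde{\Delta}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\sgn}{\operatorname{sgn}}


\begin{document}

\title{A $(q,t)$-analogue of the Macdonald-Mehta-Opdam
identity for the Coxeter groups $H_3$ and $H_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The Macdonald-Mehta-Opdam identity computes the Gaussian average of a
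power of the discriminant of any finite Coxeter group
\cite{M,O1,O2}; Etingof \cite{E} gave a proof that treats all these groups
alike. For Weyl groups the identity is the limit as $q\to 1$ of
Cherednik's difference Macdonald-Mehta identity \cite{C}, which
Chalykh and Etingof \cite{CE} rederived from the difference
Baker-Akhiezer function of \cite{Ch}. This $q$-theory is built on a lattice in
the reflection representation. As far as we know, it has had
no counterpart for non-crystallographic groups
(cf.\ \cite{CE}, Section 5.5).

We construct a difference Baker-Akhiezer function and prove a
$(q,t)$-Macdonald-Mehta identity for $H_3$, $H_4$ and $H_2=I_2(5)$.
The statement and the proof apply word for word to the simply laced Weyl groups,
where they give back the known results. So every irreducible finite Coxeter
group of rank at least $3$ now has such an identity.
The remaining non-crystallographic dihedral groups are not treated.

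The idea is to regard the usual Baker-Akhiezer function $\Psi(x,y)$
of a root system $\Sigma$ as a function of a single variable,
attached to the root system $\Sigma\times\Sigma$. For $H_2,H_3,H_4$ we replace
$\Sigma\times \Sigma$ by the unfoldings $A_4,D_6,E_8$, and the
plane wave $q^{(x,y)}$ by the indefinite Gaussian $q^{(x,Bx)/2}$, where $B$ is
multiplication by the golden ratio. The simplest case of the result for $H_4$ is
$$
\sum_{w\in W(E_8)}\sgn(w)\,q^{\frac{(\rho,B\rho)-(w\rho,Bw\rho)}{2}}
=14400\,(q)_1(q)_{11}(q)_{19}(q)_{29}.
$$
Here and below $(z)_n=\prod_{j=0}^{n-1}(1-q^jz)$ for $0\le n\le\infty$.

\section{Preliminaries}

\subsection{Coxeter groups and their unfoldings}

Throughout, $W$ is a finite Coxeter group of rank $r$ whose Coxeter matrix has
off-diagonal entries in $\{2,3,5\}$, that is, a product of groups of
types $A,D,E,H$. Standard facts about such groups may be found in \cite{Hu}.
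Let $\h$ be the real reflection representation, with inner product
$\langle\,,\rangle$. Let $\Sigma\subset\h$ be the roots, of squared length
$2$, let $\alpha_1,\dots,\alpha_r$ be the simple ones, and let $\sigma_\alpha\in W$
be the reflection in $\alpha$. We write $N=|\Sigma_+|$, $d_1,\dots,d_r$ for the
degrees of $W$, and
$$
\Delta(x)=\prod_{\alpha\in\Sigma_+}\langle\alpha,x\rangle,\qquad
W(u)=\prod_{i=1}^r\frac{1-u^{d_i}}{1-u}.
$$
We use the Macdonald-Mehta-Opdam identity in the following form.

\begin{theorem}\label{mmo}
For an integer $n\ge0$ and $\xi$ in the open dominant chamber,
$$
(2\pi)^{-r/2}\int_{\h+i\xi}e^{-\langle x,x\rangle/2}\Delta(x)^{-2n}dx
=(-1)^{Nn}\prod_{i=1}^r\frac{n!}{(nd_i)!}.
$$
\end{theorem}

Indeed, it is shown in \cite{E} that this integral, with $\Delta^{2k}$ in
place of $\Delta^{-2n}$, equals
$|W|^{-1}W(e^{2\pi ik})\prod_j\Gamma(1+kd_j)/\Gamma(1+k)$.
One then applies the reflection formula for $\Gamma$ (see also \cite{FHV}).

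Let $\phi=(1+\sqrt5)/2$, $Q=\bigoplus_i\Z[\phi]\alpha_i$ and
$V=Q\otimes_\Z\mathbb R$, so that $\dim V=2r$. Let $B$ be the operator on $V$
induced by multiplication by $\phi$ on $Q$. For $x,y\in Q$ define
integers $(x,y)$ by
\begin{equation}\label{form}
\langle x,y\rangle=(x,y)+(x,By)\phi.
\end{equation}
It is well known \cite{L,MP} that $(\,,)$ is a Euclidean inner product on $V$ and
that $R=\Sigma\sqcup B\Sigma$ is a simply laced root system, with root lattice $Q$
and simple roots $\alpha_i,B\alpha_i$. A Weyl factor of $W$ contributes two
copies of its root system to $R$, and $H_2,H_3,H_4$ contribute $A_4,D_6,E_8$.
The operator $B$ is symmetric, $B^2=B+1$, and $(\gamma,B\gamma)$ is even for
$\gamma\in Q$. For $\alpha\in\Sigma$ the roots $\alpha$ and $B\alpha$ are orthogonal,
and $\sigma_\alpha=s_\alpha s_{B\alpha}$, where $s_\beta$ is the
reflection of $V$ in $\beta$. Thus $W$ is a subgroup of the Weyl group $\tW$ of $R$,
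and it commutes with $B$. Its longest element sends $R_+$ to $-R_+$, and
its degrees occur among those of $\tW$. We write $\tW(u)$ for the
Poincar\'e polynomial of $\tW$.

Let $\rho$ be the half-sum of $R_+$, let $Q_+$ be the monoid generated by $R_+$, and put
$\hgt\gamma=(\rho,\gamma)$ and $x^2=(x,x)$. For $\gamma\in Q_+$ we have
$B\gamma\in Q_+$ and $\hgt B\gamma\ge\hgt\gamma$. Finally, let
$$
\cN_m=\sum_{\alpha\in R_+}[-m\alpha/2,m\alpha/2].
$$
This is the polytope with vertices $mw\rho$, $w\in\tW$.

\subsection{Baker-Akhiezer functions}

Let $0<q<1$ and let $m\ge0$ be an integer. For $x\in V_\C$ put
$X^\gamma=q^{(\gamma,x)}$, and define $Y^\gamma,Z^\gamma$ from $y,z$ in the
same way. If $F$ is a series in $X$, then $[X^\gamma]F$ denotes a coefficient,
and $F(u^\rho)$ is the result of substituting $X^\gamma=u^{\hgt\gamma}$. Set
$$
D_m(X)=\prod_{\alpha\in R_+}(qX^\alpha)_m,\qquad
\bar D_m(X)=\prod_{\alpha\in R_+}(q^{-m}X^\alpha)_m,
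$$
$$
\Theta_m(x)=X^{-2m\rho}D_m(X)\bar D_m(X)=\prod_{\alpha\in R_+}\theta(X^\alpha),
\qquad
\delta(x)=X^{-\rho}\prod_{\alpha\in R_+}(1-X^\alpha),
$$
where $\theta(v)=\prod_{j=1}^m(v+v^{-1}-q^j-q^{-j})$.
Up to a constant, $1/\Theta_m$ is Macdonald's weight function at $t=q^{-m}$.

An integral with no indicated domain is taken over $\xi+iV$, where
$(\alpha,\xi)$ is large for all $\alpha\in R_+$. The measure is normalized by
$\int q^{-y^2/2}dy=1$. Since $2-B=B^{-2}$ and $\det B=\pm1$, we have
\begin{equation}\label{gauss}
\int q^{(x,y)-y^2/2}dy=q^{x^2/2},\qquad
\int q^{(x,y)+(y,By)/2-y^2}dy=q^{(Bx)^2/2}.
\end{equation}

\begin{definition}
An entire function $f$ on $V_\C$ is {\em $m$-quasi-invariant along $\alpha\in R$} if
$f(x)=f(x-j\alpha)$ whenever $X^\alpha=q^j$ with $1\le j\le m$. It is
{\em $m$-quasi-invariant} if this holds for all $\alpha\in R$.
\end{definition}

The $m$-quasi-invariants along $\alpha$ form a ring, which contains $q^{\pm x^2/2}$
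and the $s_\alpha$-invariant Laurent polynomials. Adjacent vertices of $\cN_m$
differ by $m$ times a root, so {\em an $m$-quasi-invariant takes the same value at
all the points $mw\rho$}.

The next theorem holds for every simply laced root system.

\begin{theorem}\label{ba}
(a) (\cite{Ch}; see also \cite{CE}, Section 3.) There is a polynomial
$\cP_m(X,Y)=\cP_m(Y,X)$, with exponents in $Q\cap(m\rho+\cN_m)$ and
with $\cP_m(X,0)=D_m(X)$, such that
$$
\Psi_m(x,y)=q^{(x,y)}X^{-m\rho}Y^{-m\rho}\cP_m(X,Y)
$$
is $m$-quasi-invariant in each variable and $\Psi_m(wx,wy)=\Psi_m(x,y)$
for $w\in\tW$.

(b) (\cite{CE}, Theorem 5.1.) One has
$$
\int\frac{\Psi_m(x,z)\Psi_m(z,y)}{\Theta_m(z)}\,q^{-z^2/2}dz
=q^{(x^2+y^2)/2}\,\Psi_m(x,y).
$$
\end{theorem}

The normalization in \cite{CE} produces a constant factor in (b). With ours
this factor is $1$, as one sees by expanding both sides in $X,Y$ and
comparing the lowest terms.

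\subsection{Admissible series}

A series in $\Z((q))[[x_1,\dots,x_l]]$ is {\em admissible} if it has the form
$$
\prod_{\mathbf n\in\Z_{\ge0}^l\setminus0}\ \prod_{j\in\Z}
(q^jx^{\mathbf n})_\infty^{c(j,\mathbf n)},
$$
where for each $\mathbf n$ only finitely many of the integers $c(j,\mathbf n)$ are
nonzero. These integers are determined by the series.

\begin{theorem}\label{ks} (Kontsevich and Soibelman, \cite{KS}, Theorem 9.)
If $\sum a_{\mathbf n}x^{\mathbf n}$ is admissible and $\mathcal Q$ is an
integer-valued quadratic form on $\Z^l$, then
$\sum q^{\mathcal Q(\mathbf n)}a_{\mathbf n}x^{\mathbf n}$ is admissible.
\end{theorem}

\section{The main theorem}

Let $u$ be a formal variable, which plays the role of $t^{-1}$. Put
$$
\mu(X)=\prod_{\alpha\in R_+}
\frac{(X^\alpha)_\infty(qX^\alpha)_\infty}
{(u^{-1}X^\alpha)_\infty(quX^\alpha)_\infty}
=\sum_{\gamma\in Q_+}\mu_\gamma X^\gamma .
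$$
At $u=q^m$ this is $D_m/\bar D_m$. We write each positive rational number
in lowest terms as $s=b_s/a_s$. A {\em configuration} is a finitely supported
family $\Gamma=(\gamma_s)$ of elements of $Q_+$, indexed by the positive rationals.
We attach to it
$$
\mathbf a=\sum_s a_s\gamma_s,\qquad \mathbf b=\sum_sb_s\gamma_s,\qquad
\mu_\Gamma=\prod_s\mu_{\gamma_s},
$$
$$
E(\Gamma)=\frac12\sum_{s,s'}\min(a_sb_{s'},a_{s'}b_s)\,(\gamma_s,\gamma_{s'}).
$$
Our main object is the following sum over the configurations supported in
the interval $(0,\phi)$:
$$
K(X)=\sum_{\operatorname{supp}\Gamma\subset(0,\phi)}
q^{E(\Gamma)+(\mathbf b,B\mathbf b)/2}\,\mu_\Gamma\,X^{\mathbf a+B\mathbf b}.
$$
Each coefficient of $K$ is a finite sum. The coefficient $\mu_\gamma$ has order at least
$-\hgt\gamma$ in $u$, so $\Gamma$ contributes to $K(u^\rho)$ a term of order at least
$\sum(a_s+b_s-1)\hgt\gamma_s$. Hence $K(u^\rho)$ is a well defined power series in $u$.

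For a series $F$ we write $\widehat F(x)=q^{(x,Bx)/2}X^{-m\rho}F(X)$.

\begin{theorem}\label{maint}
(i) (The Baker-Akhiezer function of $W$) For each integer $m\ge0$ there is a unique
polynomial $P_m$, with exponents in $Q\cap(m\rho+\cN_m)$ and constant term $1$,
such that $\psi_m=\widehat{P}_m$ is $m$-quasi-invariant. It equals
$D_m\cdot K|_{u=q^m}$. The function $\psi_m$ is $W$-invariant, and
\begin{equation}\label{eigen}
\int\frac{\Psi_m(x,y)\psi_m(y)}{\Theta_m(y)}\,q^{-y^2}dy=q^{x^2/2}\psi_m(x).
\end{equation}

(ii) (The $(q,t)$-Macdonald-Mehta identity) In $\Z[[q,u]]$ one has
$$
K(u^\rho)=\prod_{i=1}^r\frac{(qu^{d_i})_\infty}{(qu)_\infty}.
$$

(iii) (Integral forms) For integers $m\ge0$ and $k\ge1$,
\begin{equation}\label{neg}
\int\frac{\psi_m(y)}{\Theta_m(y)}\,q^{-y^2}dy
=q^{m^2(B\rho)^2/2}\prod_{i=1}^r\frac{(q)_m}{(q)_{md_i}},
\end{equation}
\begin{equation}\label{pos}
\int\psi_{k-1}(y)\,\delta(y)\,q^{-y^2}dy
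=|W|\,q^{k^2(B\rho)^2/2}\prod_{i=1}^r\prod_{j=k}^{kd_i-1}(1-q^{-j}).
\end{equation}
\end{theorem}

Formula (\ref{neg}) deforms Theorem \ref{mmo}. Formula (\ref{pos}) deforms the usual
identity with $k>0$: its right side, divided by $(1-q^{-1})^{Nk}$, tends to
$\prod_i(kd_i)!/k!$ as $q\to1$. Since $P_0=1$, the case $k=1$ of (\ref{pos})
becomes, after replacing $q$ by $q^{-1}$,
$$
\sum_{w\in\tW}\sgn(w)\,q^{\frac{(\rho,B\rho)-(w\rho,Bw\rho)}{2}}
=|W|\prod_{i=1}^r(q)_{d_i-1}.
$$

\begin{remark}\label{weyl}
Suppose that $W$ is a Weyl group. Then $V=\h\oplus\h$, and
the uniqueness in (i) gives $\psi_m(x,y)=q^{y^2/2}\Psi_m(x,y)$ and $P_m=\cP_m$, where
$\Psi_m,\cP_m$ now refer to $\Sigma$. Taking $x=y=m\rho$ in Theorem \ref{ba}(b)
for $\Sigma$ and using (\ref{const}) below, one finds that $K(u^\rho)$ at $u=q^m$
equals, up to a power of $q$, the $q$-Macdonald-Mehta integral
$\int q^{-z^2/2}\Theta_m(z)^{-1}dz$ of $\Sigma$. In this case, then, (ii) is
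Cherednik's identity in the form given in \cite{CE}.
\end{remark}

The proof has three stages. We first obtain $\psi_m$ as the fixed point of an
integral operator. Next we show that $K(u^\rho)$ is a finite product of
$q$-Pochhammer symbols. Finally we identify the product by letting $q$ tend to an
arbitrary root of unity, where Theorem \ref{mmo} appears.
Several ingredients are adapted from earlier work: the cancellation of residues from
\cite{CE}, the analysis of Newton polytopes from \cite{Ch}, and the relation
between shifted Macdonald-Mehta integrals and rational Baker-Akhiezer functions
from \cite{FHV}.

\section{Proof of the main theorem}

We omit the subscript $m$ when it is fixed. Along with $K$, consider the sum
$$
\cK(X,Y)=\sum_\Gamma q^{E(\Gamma)}\mu_\Gamma X^{\mathbf a}Y^{\mathbf b}
$$
over all configurations.

\begin{proposition}\label{rec}
We have
\begin{equation}\label{rec1}
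\cK(X,Y)=\sum_{\nu\in Q_+}q^{\nu^2/2}X^\nu Y^\nu\,[Z^\nu]\,
\cK(X,Z)\mu(Z)\cK(Z,Y),
\end{equation}
\begin{equation}\label{rec2}
K(X)=\sum_{\nu\in Q_+}q^{(B\nu)^2/2}X^{B^2\nu}\,[Y^\nu]\,
\cK(X,Y)\mu(Y)K(Y).
\end{equation}
Moreover, $K(u^\rho)\in1+qu\,\Z[[q,u]]$.
\end{proposition}

\begin{proof}
Split a configuration into its parts with $s<1$, $s=1$ and $s>1$. They will
correspond to the three factors on the right. We reparametrize
the pairs $(a,b)=(a_s,b_s)$ of the first and third parts by coprime positive pairs
$(\hat a,\hat b)$, preserving the order of the slopes, and we attach a number
$\omega=\omega_s$ to each $s$. Note that $\min(ab',a'b)=ba'$ for $s\le s'$.

For (\ref{rec1}), write $(a,b)=(\hat a+\hat b,\hat b)$ if $s<1$ and
$(a,b)=(\hat a,\hat a+\hat b)$ if $s>1$, and put $\omega=\min(a,b)$.
For $s\le s'$, the difference $ba'-\omega\omega'$ equals $\hat b\hat a'$ if $s,s'$
are both less than $1$ or both greater than $1$, and equals $0$ otherwise.
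So $E(\Gamma)$ is $\nu^2/2$ plus the values of $E$ on the two reparametrized parts,
where $\nu=\sum\omega_s\gamma_s$. This gives (\ref{rec1}).

For (\ref{rec2}), let $\Z[\phi]$ act on $V$ through $B$, and put $z=a+b\phi$.
The exponent of $X$ in $K$ is $\sum z_s\gamma_s$. In the double sum
$2E(\Gamma)+(\mathbf b,B\mathbf b)$, the term with $s\le s'$ is
$(\gamma_s,bz'\gamma_{s'})$. There are three cases.
\begin{itemize}
\item If $s<1$, write $(a,b)=(\hat a+\hat b,\hat b)$ and put $\omega=\hat b$.
Then $z=\hat a+\phi^2\omega$.
\item If $s=1$, put $\omega=1$. Then $z=\phi^2\omega$.
\item If $1<s<\phi$, write $(a,b)=(\hat a+\hat b,\hat a+2\hat b)$ and put
$\omega=\hat z=\hat a+\hat b\phi$. Then $z=\phi^2\omega$, and
$\hat b/\hat a$ runs over all rationals in $(0,\phi)$.
\end{itemize}
For $s\le s'$, the difference $bz'-\phi^2\omega\omega'$ equals $\hat b\hat a'$ if $s'<1$,
equals $\hat b\hat z'$ if $s>1$ (because $(2-\phi)\phi^2=1$), and equals $0$ otherwise.
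This gives (\ref{rec2}), again with $\nu=\sum\omega_s\gamma_s$.

Repeating these splittings, we write the exponent of $q$ attached to a nonzero configuration
as a sum of terms $\nu^2/2$ and $(B\nu)^2/2$, the first of which is
positive. This proves the last assertion.
\end{proof}

From now on put $P=P_m=D\cdot K|_{u=q^m}$. This is a power series with coefficients in
$\Z[q^{\pm1}]$ and constant term $1$. Define an operator $T$ on $\C[[Q_+]]$ by
$$
TF=\sum_{\nu\in Q_+}q^{(B\nu)^2/2}X^{B^2\nu}\,[Y^\nu]\,
\frac{\cP(X,Y)F(Y)}{D(Y)\bar D(Y)}.
$$

\begin{corollary}\label{fix}
We have $TP=P$, and $T^nF\to P$ formally for every $F$ with constant term $1$. Also,
\begin{equation}\label{const}
\cP(q^{m\rho},Y)=D(q^{m\rho}).
\end{equation}
\end{corollary}

\begin{proof}
Expand $1/\Theta(z)$ in Theorem \ref{ba}(b) in powers of $Z$ and integrate termwise
using (\ref{gauss}). We find that $\cP(X,Y)/(D(X)D(Y))$ satisfies (\ref{rec1})
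at $u=q^m$. Like $\cK$, it equals $1$ when $X=0$ or $Y=0$. Given this, (\ref{rec1})
determines the coefficients by induction on the total height. Hence
$\cP(X,Y)=D(X)D(Y)\cK(X,Y)|_{u=q^m}$, and (\ref{rec2}) becomes $TP=P$. If all the
terms of a series have height at least $n$, then those of its image under $T$ have
height at least $2n$. So $T^n(F-P)\to0$.

By quasi-invariance, $\Psi(m\rho,y)=\Psi(-m\rho,y)$. The exponents of this Laurent
polynomial lie in $(m\rho+\cN_m)\cap(-m\rho+\cN_m)=\{0\}$. Thus $\cP(q^{m\rho},Y)$
does not depend on $Y$, which gives (\ref{const}).
\end{proof}

\begin{proposition}\label{exist}
The series $P$ is a polynomial. The function $\psi=\widehat P$ is $W$-invariant and
$m$-quasi-invariant, and it satisfies (\ref{eigen}).
\end{proposition}

\begin{proof}
Fix a simple root $\alpha$ of $\Sigma$, and put $\alpha'=B\alpha$ and
$\sigma=s_\alpha s_{\alpha'}$. Grade $\C[[Q_+]]$ by $\deg X^\gamma=(\gamma,\eta)$,
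where $\eta$ pairs to $0$ with $\alpha,\alpha'$ and to $1$ with the other simple roots of $R$.
Call a polynomial $F$ {\em good} if $\widehat F$ is $\sigma$-invariant and
$m$-quasi-invariant along $\alpha$ and $\alpha'$. Both $\eta$ and $B\eta$ are orthogonal to
$\alpha,\alpha'$. So by translating $x$ along $\eta$ we see that the homogeneous
components of a good polynomial are good.

Let $M$ be the space of series whose homogeneous components are all good polynomials.
A $\sigma$-stable subset of $-m\rho+Q_+$ of bounded degree is finite, since
$\sigma$ negates $\alpha$ and $\alpha'$. Hence $M$ is finite dimensional in each degree, and
is therefore closed under formal limits.

The space $M$ contains a series with constant term $1$. Indeed,
with $v=(\alpha,x)$ and $v'=(\alpha',x)$,
$$
(x,Bx)/2-m(\rho,x)=vv'/2+v'^2/4-m(v+v')/2+\cdots,
$$
where the omitted terms depend only on the projection of $x$ to
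$\{\alpha,\alpha'\}^\perp$. So the polynomial $\cP_m$ of the root system $A_1$,
evaluated at $(X^\alpha,X^{\alpha'})$, is good.

We claim that $TM\subset M$. Write $D\bar D=CC'$, where $C$ consists of the factors
belonging to $\alpha$ and $\alpha'$. The homogeneous components of $1/C'$ are
polynomials invariant under $s_\alpha$ and $s_{\alpha'}$, so division by $C'$
preserves $M$. Let $T'$ be defined like $T$, with $C$ in place of $D\bar D$.
It suffices to show that $T'F$ is good whenever $F$ is good.

The series $T'F$ has bounded degree and converges for all $x$. By (\ref{gauss}),
$$
q^{x^2/2}\,\widehat{T'F}(x)=\int
\frac{H(x,y)\,dy}{\theta(Y^\alpha)\theta(Y^{\alpha'})},\qquad
H(x,y)=\Psi(x,y)\widehat F(y)\,q^{-y^2}\,Y^{m(2\rho-\alpha-\alpha')}.
$$
The right side is $m$-quasi-invariant in $x$, because $\Psi$ is. Replacing $x$ by
$\sigma x$ has the same effect as replacing the contour $\xi+iV$ by $\sigma\xi+iV$.
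Let us move the contour first in the direction of $\alpha$, and then in the direction of $\alpha'$.
In the first move we cross simple poles at $(\alpha,y)=c\pm j$, where $q^c=1$ and
$1\le j\le m$. The residues of $1/\theta(Y^\alpha)$ at $c+j$ and $c-j$ are opposite.
The values of $H$ at these two points are equal, since $H$ is $m$-quasi-invariant
along $\alpha$ in the variable $y$. So the residues cancel in pairs, and the same happens
in the second move. Thus $\widehat{T'F}$ is $\sigma$-invariant.
As $T'F$ has bounded degree, it is a polynomial, and the claim follows.

By Corollary \ref{fix}, $P\in M$, and this holds for every simple root $\alpha$ of $\Sigma$.
So the formal sum $X^{-m\rho}P$ is $W$-invariant. Its exponents lie in $-m\rho+Q_+$, and,
by applying the longest element of $W$, also in $m\rho-Q_+$. Hence $P$ is a polynomial.
Every root of $R$ is $W$-conjugate to a simple one, so $\psi$ is $m$-quasi-invariant.
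Finally, by (\ref{gauss}), equation (\ref{eigen}) is a restatement of $TP=P$.
\end{proof}

\begin{lemma}\label{edge}
Let $F\ne0$ be a Laurent polynomial with exponents in a coset of $Q$. Suppose that
$q^{\varepsilon(x,Bx)/2}F$ is $m$-quasi-invariant, where $\varepsilon=\pm1$.
Let $\alpha\in R$, and let $\xi\in\alpha^\perp$ be generic. Then the sum of those terms
$c_\lambda X^\lambda$ of $F$ for which $(\lambda,\xi)$ is minimal is divisible by
$$
\prod_{j=1}^m(1-q^{\kappa j}X^\alpha),\qquad
\kappa=\varepsilon\operatorname{sign}(B\alpha,\xi).
$$
The Newton polytope of $F$ has $\cN_m$ as a Minkowski summand.
\end{lemma}

\begin{proof}
Since $\xi$ is generic, $(B\alpha,\xi)\ne0$ and the sum in question has the form
$X^\lambda p(X^\alpha)$. Regarding $F$ as a function of $x$, we have
$$
q^{\varepsilon j\tau(B\alpha,\xi)}F(\tau\xi+j\alpha/2)=F(\tau\xi-j\alpha/2).
$$
Letting $\tau\to+\infty$ and comparing rates of growth, we get $p(q^{-\kappa j})=0$.

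It follows that the gradient of the concave function $\min_\lambda(\lambda,\xi)$ jumps by at
least $m\alpha$ across generic points of $\alpha^\perp$. So the piecewise linear function
$$
\min_\lambda(\lambda,\xi)+\frac m2\sum_{\alpha\in R_+}|(\alpha,\xi)|
$$
is still concave. This is equivalent to the last assertion.
\end{proof}

We can now finish the proof of (i). The Newton polytope of $X^{-m\rho}P$ has the form
$\cN_m+\cN'$. For strictly dominant $\xi$, the function $(\cdot,\xi)$ has the same range
$[-m(\rho,\xi),m(\rho,\xi)]$ on this polytope and on $\cN_m$. Hence $\cN'=\{0\}$.
If there were two polynomials as in (i), the Newton polytope of their difference
would be a proper subset of $m\rho+\cN_m$ containing a translate of
$\cN_m$, which is impossible. This proves (i).

We turn to (ii). For a chamber $C$ of $R$, let $h(C)$ be the number of $\alpha\in\Sigma_+$
such that $\alpha$ and $B\alpha$ have opposite signs on $C$. The following lemma is closely
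related to the Poincar\'e series of quasiparabolic subgroups studied by Rains and
Vazirani (\cite{RV}, Section 8 and Example 9.5).

\begin{lemma}\label{poin}
The polynomial $\Pi(u)=\sum_Cu^{h(C)}$ equals $|W|\,\tW(u)/W(u)$.
\end{lemma}

\begin{proof}
Let $V_+\subset V$ be the $\phi$-eigenspace of $B$. The orthogonal projection to it is
$x_+=(B+\phi^{-1})x/\sqrt5$. We have $V_+\cong\h$ as a representation of $W$, and
the mirrors of $R$ cut out on $V_+$ the reflection arrangement of $W$. Let $F$ be a face
of this arrangement. Let $d(F,C)$ be the number of mirrors of $R$ that strictly separate
$F$ from $C$, and let $h_F(C)$ count those roots in the definition of $h(C)$ that vanish on $F$.
We compute
$$
S=\sum_{F,C}(-1)^{r-\dim F}u^{d(F,C)+h_F(C)}
$$
in two ways.

If $F$ has type $J\subset\{1,\dots,r\}$, then the sum over $C$ is
$\Pi_J(u)\tW(u)/\tW_J(u)$, where $\Pi_J$ and $\tW_J$ are attached to the parabolic subgroup
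$W_J$. There are $|W|/|W_J|$ such faces.

Now fix $C$. Each pair $\{\alpha,B\alpha\}$ with opposite signs on $C$
contributes exactly $1$ to the exponent. For each of the other $N-h(C)$ pairs, choose the
sign of $\alpha$ so that $\alpha>0$ on $C$. Such a pair contributes the factor
$u^2+(1-u^2)\mathbf 1_{\alpha\ge0}(F)$. Expand the product of these factors. Any nonempty set
of the inequalities $\alpha\ge0$ defines a closed cone in $V_+$ that is not a
linear subspace, since the inequalities hold strictly at $x_+$ for $x\in C$. The alternating
sum over the faces contained in such a cone is zero. So the sum over $F$ is
$u^{h(C)}u^{2(N-h(C))}$. Comparing the two computations of $S$, we obtain
\begin{equation}\label{sol}
\sum_J(-1)^{|J|}\frac{|W|}{|W_J|}\frac{\tW(u)}{\tW_J(u)}\,\Pi_J(u)=u^{2N}\Pi(u^{-1}).
\end{equation}

The claimed formula is a polynomial of degree $N$. It also satisfies (\ref{sol}), by the identity
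$\sum_J(-1)^{|J|}/W_J(u)=u^N/W(u)$ (\cite{Hu}, 1.11).
Let $\Xi$ be its difference with $\Pi$. By induction on the rank,
$(-1)^r\Xi(u)=u^{2N}\Xi(u^{-1})$. Since $\deg\Xi\le N$, the polynomial $\Xi$ is a multiple
of $u^N$. But $\Xi(1)=0$, so $\Xi=0$.
\end{proof}

Let $\bar\psi_m$ be obtained from $\psi_m$ by replacing $q$ with $q^{-1}$ everywhere.
Quasi-invariance amounts to a system of polynomial identities in $q$, so $\bar\psi_m$ is again
$m$-quasi-invariant.

\begin{proposition}\label{wr}
For $k\ge1$,
$$
\sum_{w\in\tW}\sgn(w)\,\psi_k(wx)\bar\psi_{k-1}(wx)
=\Pi(q^k)\,\delta(x)\Theta_{k-1}(x).
$$
In particular,
\begin{equation}\label{wr2}
\psi_k(k\rho)\sum_{w\in\tW}\sgn(w)\,\bar\psi_{k-1}(kw\rho)
=\Pi(q^k)\,\delta(k\rho)\Theta_{k-1}(k\rho).
\end{equation}
\end{proposition}

\begin{proof}
An antisymmetric $(k-1)$-quasi-invariant Laurent polynomial with exponents in $\rho+Q$
vanishes when $X^\alpha=q^j$, $|j|<k$. So it is divisible by $\delta\Theta_{k-1}$,
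whose Newton polytope is $\cN_{2k-1}$. Therefore
\begin{quote}
$(*)$ if the exponents of such a polynomial lie in $\cN_{2k-1}$, then it equals
$\delta\Theta_{k-1}$ times its coefficient of $X^{-(2k-1)\rho}$.
\end{quote}
In $\psi_k\bar\psi_{k-1}$ the Gaussians cancel, and we get a $(k-1)$-quasi-invariant
Laurent polynomial with Newton polytope $\cN_{2k-1}$. So $(*)$ applies to its
antisymmetrization.

Let $c(C)$ be the coefficient of $\psi_k\bar\psi_{k-1}$ at the vertex that minimizes
$(\cdot,\xi)$ for $\xi\in C$. For the dominant chamber $C_0$ we have $c(C_0)=1$, because by
$W$-invariance the coefficients of $\psi_m$ at $-m\rho$ and $m\rho$ are both $1$.
Let us cross a wall from the side $\alpha>0$ to the side $\alpha<0$, at a generic point $\xi$.
Then $h$ increases by $\kappa=\operatorname{sign}(B\alpha,\xi)$.
(If $\alpha=B\beta$ with $\beta\in\Sigma$, note that $(B\alpha,\xi)=(\beta,\xi)$.)
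Lemma \ref{edge} determines the corresponding edges of $\psi_k$ and $\bar\psi_{k-1}$ up to
scalars, and shows that $c$ is multiplied by
$$
(-1)^kq^{\kappa k(k+1)/2}\cdot(-1)^{k-1}q^{-\kappa k(k-1)/2}=-q^{\kappa k}.
$$
Hence $\sgn(w)c(wC_0)=q^{kh(wC_0)}$, and the coefficient needed in $(*)$ is $\Pi(q^k)$.
Formula (\ref{wr2}) follows because $\psi_k(kw\rho)$ does not depend on $w$.
\end{proof}

Write $G(q,u)=K(u^\rho)$. At $u=q^m$, the coefficient of $X^\gamma$ in $K$ has order at
least $-m\hgt(\gamma)/2$ in $q$. So for $m\ge1$ we may substitute $X=q^{m\rho}$ in
$P=DK$, and we get
\begin{equation}\label{spec}
G(q,q^m)=P_m(q^{m\rho})/D_m(q^{m\rho}).
\end{equation}

\begin{corollary}\label{finite}
The series $G$ is a finite product $\prod_{j,d\ge1}(q^ju^d)_\infty^{c_{jd}}$, with
$c_{jd}\in\Z$ and $\sum c_{jd}=0$.
\end{corollary}

\begin{proof}
Modulo any given power of $u$, only finitely many slopes $s$ contribute to $G$.
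For each of them introduce variables $x_{s,\beta}$, indexed by the simple roots $\beta$ of $R$.
By the definition of $\mu$, the series
$\prod_s\sum_\gamma u^{\hgt\gamma}\mu_\gamma x_s^\gamma$ is admissible in the variables
$u,x_{s,\beta}$. Apply Theorem \ref{ks} to the form $E(\Gamma)+(\mathbf b,B\mathbf b)/2$,
and substitute for $x_{s,\beta}$ the positive power $u^{a_s+b_s\hgt B\beta-1}$.
This shows that $G$ is admissible as a series in $u$. Since $G\in1+qu\Z[[q,u]]$, we get
$G=\prod_{j,d\ge1}(q^ju^d)_\infty^{c_{jd}}$, with finitely many $c_{jd}\ne0$ for each $d$.

Write $G(q,q^m)=\prod_{n\ge1}(1-q^n)^{e_n}$. Then
$e_n-e_{n-1}=\sum_{j+md=n}c_{jd}$. Let $L$ be the largest degree of $\tW$. By
(\ref{spec}), (\ref{wr2}) and Lemma \ref{poin}, all zeros and poles in $\C$ of the rational
function $G(q,q^m)\in\mathbb Q(q)$ are roots of unity of order at most $Lm$. So $e_n=0$ for $n>Lm$.

Fix $d_0>L$ and $j_0\ge1$. Choose $m$ larger than $j_0$ and larger than every $j$ such that
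$c_{jd}\ne0$ for some $d\le d_0$. For $n=j_0+md_0$ we then have
$c_{j_0d_0}=e_n-e_{n-1}=0$. So the product is finite, and $\sum c_{jd}=e_n=0$ for large $n$.
\end{proof}

To find the exponents $c_{jd}$, we degenerate to the rational case. Call an entire function
$f$ on $V_\C$ a {\em rational $n$-quasi-invariant} if $f(x)-f(s_\alpha x)$ is divisible by
$(\alpha,x)^{2n+1}$ for all $\alpha\in R$. Let $\tD(x)=\prod_{\alpha\in R_+}(\alpha,x)$,
a polynomial of degree $2N$.

\begin{lemma}\label{rat}
If $p\ne0$ is a polynomial and $e^{(x,Bx)/2}p(x)$ is a rational $n$-quasi-invariant, then
the top homogeneous part of $p$ is divisible by $\tD^n$. In particular, there is
at most one such polynomial with top part $\tD^n$.
\end{lemma}

\begin{proof}
Fix $\alpha\in R$ and put $v=(\alpha,x)$. Since $B\alpha$ is not proportional to $\alpha$,
we can choose coordinates $v',z_1,z_2,\dots$ on $\alpha^\perp$ such that
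$(x,Bx)/2-vv'$ is even in $v$. The condition on $e^{vv'}p$ is preserved by
rescaling the $z_i$, and also by $(v,v')\mapsto(cv,v'/c)$. So we may assume that
$p=v'^{\,l}z^{\mathbf n}g(vv')$, with $l\in\Z$ and $g$ a polynomial. The condition then says that
$e^\tau g(\tau)-e^{-\tau}g(-\tau)$ vanishes at $0$ to order at least $2n+1$. This function is
a nonzero solution of a constant coefficient differential equation of order
$2\deg g+2$. Hence $\deg g\ge n$, and the top term of $p$ is divisible by $v^n$.
\end{proof}

We denote the polynomial with top part $\tD^n$ by $p_n$. Its existence is part of the
next statement.

\begin{proposition}\label{limit}
Let $\zeta$ be a primitive $\ell$-th root of unity, and let $m=\ell n$. Substitute
$q=\zeta e^{\hbar^2}$ and $X^\gamma=e^{\hbar(\gamma,x)}$ in $P_m$. Then
$$
P_m=(\ell\hbar)^{2Nn}\bigl(p_n(x)+O(\hbar)\bigr).
$$
\end{proposition}

\begin{proof}
At $q=\zeta$ we have $D_m=\bar D_m$, so $\mu=1$, $K=1$ and
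\begin{equation}\label{atz}
P_m|_{q=\zeta}=\prod_{\alpha\in R_+}(1-X^{\ell\alpha})^n.
\end{equation}
Let $\hbar^Ip(x)$ be the first nonzero term of the expansion of $P_m$ in $\hbar$. Then
$p$ is a polynomial of degree at most $I$, and $I\le2Nn$ by (\ref{atz}).

For $1\le j\le m$ put $v=q^j$. The quasi-invariance of $\psi_m$ says that when $X^\alpha=v$,
$$
P_m(X)=X^{-jB\alpha}\,v^{j(\alpha,B\alpha)/2+m(\rho,\alpha)}\,P_m(v^{-\alpha}X),
$$
where $(v^{-\alpha}X)^\gamma=v^{-(\alpha,\gamma)}X^\gamma$. This identity is algebraic, so
it holds for all $q\in\C^\times$. If $\ell$ divides $j$, then $v=e^{j\hbar^2}$. Therefore
the function $f_\hbar(x)=e^{(x,Bx)/2-m\hbar(\rho,x)}P_m$ satisfies
$f_\hbar(x)=f_\hbar(s_\alpha x)$ on the $2n+1$ hyperplanes $(\alpha,x)=\ell j'\hbar$,
$|j'|\le n$. Dividing by $\hbar^I$ and letting $\hbar\to0$, we see that $e^{(x,Bx)/2}p$
is a rational $n$-quasi-invariant. By Lemma \ref{rat}, $\deg p=I=2Nn$. The top part of $p$
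can now be read off from (\ref{atz}): it is $\ell^{2Nn}\tD^n$.
\end{proof}

\begin{proposition}\label{value}
Let $\Lambda_n=\prod_{\alpha\in R_+}\prod_{j=1}^n(j+n\hgt\alpha)$. Then
$$
p_n(0)=(-1)^{Nn}\Lambda_n\prod_{i=1}^r\frac{n!}{(nd_i)!}.
$$
\end{proposition}

\begin{proof}
Apply Proposition \ref{limit} with $\ell=1$ to the group $\tW$ in place of $W$. By
part (i), as noted in Remark \ref{weyl}, the polynomial $P_n$ of this group is $\cP_n$.
We obtain a polynomial $\cP^0(x,y)$ with top part $\tD(x)^n\tD(y)^n$ such that
$\Psi^0=e^{(x,y)}\cP^0$ is a rational $n$-quasi-invariant in each variable.
The limit of (\ref{const}) is $\cP^0(0,y)=\Lambda_n$.

Let $V_+$ and $x_+$ be as in the proof of Lemma \ref{poin}, and let
$d\nu=(2\pi\sqrt5)^{-r/2}e^{-y^2/(2\sqrt5)}dy$, with $dy$ the Lebesgue measure on $V_+$.
For regular $\xi\in V_+$ put
$$
f(x)=\int_{V_++i\xi}\Psi^0(x,y)\,\tD(y)^{-n}\,d\nu(y).
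$$
This is a rational $n$-quasi-invariant. It does not depend on $\xi$. To see this, let $\xi$ cross
the wall of $\alpha\in\Sigma$ at a generic point, and put $v=(\alpha,y)$, so that
$(B\alpha,y)=\phi v$. Since $\sigma_\alpha=s_\alpha s_{B\alpha}$, the part of $\Psi^0(x,y)$
that is odd in $v$ is $O(v^{2n+1})$. The rest of the integrand is even in $v$ and has a pole of
order $2n$. So the residue at $v=0$ vanishes.

Completing the square gives $f(x)=e^{\sqrt5\,x_+^2/2}\,p(x)$, where
$$
p(x)=\int\frac{\cP^0(x,\sqrt5\,x_++y)}{\tD(\sqrt5\,x_++y)^n}\,d\nu(y),
$$
and the integral may be taken over any imaginary translate of $V_+$ that misses the poles.
For every $x$ we can choose a translate, by a vector in a fixed ball, on which each linear
factor of the denominator has absolute value at least $1$. So the entire function $p$
has polynomial growth, and is a polynomial. Letting $x\to\infty$ along rays on which
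$\operatorname{Im}x_+$ is regular, we find that its top part is $\tD^n$. Since
$\sqrt5\,x_+^2=(x,Bx)+x^2/\phi$, Lemma \ref{rat} gives $p=p_n$. Thus
$$
p_n(0)=\Lambda_n\int_{V_++i\xi}\tD(y)^{-n}d\nu(y).
$$
By (\ref{form}), the linear forms $\sqrt\phi\,(\alpha,y)$, $\alpha\in\Sigma$, have covariances
$\langle\alpha,\beta\rangle$ with respect to $\nu$. So there is an isomorphism $V_+\cong\h$
that takes these forms to $\langle\alpha,\cdot\rangle$ and takes $\nu$ to the standard Gaussian
measure. It takes $\tD$ to $\Delta^2$, and Theorem \ref{mmo} completes the proof.
\end{proof}

We are ready to prove (ii). Let $\zeta$ be a primitive $\ell$-th root of unity, and let
$q=\zeta e^\epsilon$ with $\epsilon=\hbar^2\to0$. For $0\le j<\ell$ we have
\begin{equation}\label{poch}
(q)_{\ell n+j}\sim(-\ell^2\epsilon)^n\,n!\,\prod_{i=1}^j(1-\zeta^i).
\end{equation}
Let $m=\ell n$. Then $D_m(q^{m\rho})\sim(\ell^2\epsilon)^{2Nn}\Lambda_n$. In Proposition
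\ref{limit} the point $X=q^{m\rho}$ corresponds to $x=m\hbar\rho$, which tends to $0$.
So (\ref{spec}) and Proposition \ref{value} give
$$
G(q,q^m)\sim(-\ell^2\epsilon)^{-Nn}\prod_{i=1}^r\frac{n!}{(nd_i)!}
\sim\prod_{i=1}^r\frac{(q)_m}{(q)_{md_i}}.
$$
Let $\Phi(q,u)$ be the ratio of the two sides of (ii). We have shown that
\begin{equation}\label{one}
\lim_{q\to\zeta}\Phi(q,q^{\ell n})=1\qquad\text{for all }\ell,n\ge1.
\end{equation}

By Corollary \ref{finite}, $\Phi$ is a finite product
$\prod_{j,d\ge1}(q^ju^d)_\infty^{f_{jd}}$ with $\sum f_{jd}=0$, so
$\Phi(q,q^m)=\prod(q)_{md+j-1}^{-f_{jd}}$. Put $f_d=\sum_jf_{jd}$, and take $\ell$ larger
than every $j$ that occurs. By (\ref{poch}) and (\ref{one}), $\sum_d df_d=0$ and
$\prod_d((nd)!)^{f_d}$ is independent of $n$. Hence the rational function
$\prod_d\prod_{i=1}^d(nd+i)^{f_d}$ of $n$ equals $1$. If $d$ were the largest index with $f_d\ne0$,
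this function would have a zero or a pole at $n=-1/d$. So all $f_d$ vanish.

It follows that $\Phi$ is a finite product $\prod_{j,d\ge1}(1-q^ju^d)^{g_{jd}}$.
Suppose that $\Phi\ne1$, and now take $\ell$ to be the largest $j$ for which some $g_{jd}$ is
nonzero. At $u=q^{\ell n}$, a factor with $j<\ell$ tends to $1-\zeta^j\ne0$, while
$1-q^\ell u^d\sim-\ell\epsilon(1+nd)$. So by (\ref{one}) the product
$\prod_d(1+nd)^{g_{\ell d}}$ is independent of $n$. This forces $g_{\ell d}=0$ for all $d$,
a contradiction. Part (ii) is proved.

It remains to deduce (iii). By (ii) and (\ref{spec}),
\begin{equation}\label{eval}
\psi_m(m\rho)=q^{m^2((\rho,B\rho)/2-\rho^2)}\,D_m(q^{m\rho})
\prod_{i=1}^r\frac{(q)_m}{(q)_{md_i}},
\end{equation}
and by (\ref{const}), $\Psi_m(m\rho,y)=q^{-m^2\rho^2}D_m(q^{m\rho})$. So (\ref{neg}) is the case
$x=m\rho$ of (\ref{eigen}).

For (\ref{pos}), we use the identity
$\prod_{\alpha\in R_+}\frac{1-u^{\hgt\alpha+1}}{1-u^{\hgt\alpha}}=\tW(u)$
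(\cite{Hu}, 3.20). It gives
$$
\delta(k\rho)\Theta_{k-1}(k\rho)
=q^{-k(2k-1)\rho^2}\,\bar D_{k-1}(q^{k\rho})\,D_k(q^{k\rho})/\tW(q^k).
$$
Substitute this, (\ref{eval}) and Lemma \ref{poin} into (\ref{wr2}), and then replace $q$ by
$q^{-1}$. With $A=q^{k(k-1)\rho^2}D_{k-1}(q^{-k\rho})\ne0$, the result is
$$
\sum_{w\in\tW}\sgn(w)\,\psi_{k-1}(kw\rho)
=A\,|W|\,q^{k^2(\rho,B\rho)/2}\prod_{i=1}^r\prod_{j=k}^{kd_i-1}(1-q^{-j}).
$$
On the other hand, the longest element of $\tW$ is even, so Theorem \ref{ba}(a) and $(*)$ give
$$
\sum_{w\in\tW}\sgn(w)\,\Psi_{k-1}(kw\rho,y)=A\,\delta(y)\Theta_{k-1}(y).
$$
Now take $m=k-1$ and $x=kw\rho$ in (\ref{eigen}), and form the alternating sum over $w$.
This yields (\ref{pos}), and the theorem is proved. \qed

\begin{thebibliography}{FHV}

\bibitem[Ch]{Ch} O. Chalykh, Macdonald polynomials and algebraic integrability,
Adv. Math. 166 (2002), 193--259.

\bibitem[CE]{CE} O. Chalykh, P. Etingof, Orthogonality relations and Cherednik
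identities for multivariable Baker-Akhiezer functions, Adv. Math. 238 (2013);
arXiv:1111.0515.

\bibitem[C]{C} I. Cherednik, Difference Macdonald-Mehta conjecture,
Internat. Math. Res. Notices 1997, no. 10, 449--467.

\bibitem[E]{E} P. Etingof, A uniform proof of the Macdonald-Mehta-Opdam identity
for finite Coxeter groups, Math. Res. Lett. 17 (2010).

\bibitem[FHV]{FHV} M. Feigin, M. Halln\"as, A. Veselov, Baker-Akhiezer functions and
generalised Macdonald-Mehta integrals, J. Math. Phys. 54 (2013); arXiv:1210.5270.

\bibitem[Hu]{Hu} J. Humphreys, Reflection groups and Coxeter groups,
Cambridge University Press, 1990.

\bibitem[KS]{KS} M. Kontsevich, Y. Soibelman, Cohomological Hall algebra, exponential
Hodge structures and motivic Donaldson-Thomas invariants, Commun. Number Theory
Phys. 5 (2011), 231--352; arXiv:1006.2706.

\bibitem[L]{L} G. Lusztig, Some examples of square integrable representations of
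semisimple $p$-adic groups, Trans. Amer. Math. Soc. 277 (1983), 623--653.

\bibitem[M]{M} I. G. Macdonald, Some conjectures for root systems,
SIAM J. Math. Anal. 13 (1982), 988--1007.

\bibitem[MP]{MP} R. Moody, J. Patera, Quasicrystals and icosians,
J. Phys. A 26 (1993), 2829--2853.

\bibitem[O1]{O1} E. Opdam, Some applications of hypergeometric shift operators,
Invent. Math. 98 (1989), 1--18.

\bibitem[O2]{O2} E. Opdam, Dunkl operators, Bessel functions and the discriminant of
a finite Coxeter group, Compositio Math. 85 (1993), 333--373.

\bibitem[RV]{RV} E. Rains, M. Vazirani, Deformations of permutation representations
of Coxeter groups, J. Algebraic Combin. 37 (2013); arXiv:1008.1037.

\end{thebibliography}

\end{document}
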